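\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{tw}{Theorem}[section]
\newtheorem{lm}[tw]{Lemma}
\newtheorem{pr}[tw]{Proposition}
\newtheorem{wn}[tw]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\gen}{\mathsf{g}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\hor}{hor}
\DeclareMathOperator{\ver}{ver}
\DeclareMathOperator{\Sym}{Sym}

\title{Isomorphisms and joinings of von Neumann flows in higher genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify von Neumann flows over almost all interval exchanges of genus at least two. Two such flows are either disjoint or isomorphic. They are isomorphic exactly when an isometry conjugates two induced maps of the bases and makes the induced roofs cohomologous. In particular the genus, the cone angles and the group of translations of the base are measure theoretic invariants, and for flows with one singularity so is the measured foliation. Over a fixed typical base the isomorphism classes form an open subset of $\R^{\gen+\kappa}$, where $\gen$ is the genus and $\kappa$ is the number of singularities.
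\end{abstract}

\section{Introduction}

The isomorphism problem has a complete answer for few natural classes of zero entropy flows with continuous spectrum. The model result is due to Ratner \cite{Ra82,Ra83}: isomorphisms and joinings of horocycle flows are algebraic. This paper gives an answer of the same kind for von Neumann flows on typical surfaces of higher genus.

Von Neumann flows \cite{vN} are special flows under piecewise smooth roofs whose jumps have non-zero sum. They have been studied mostly over rotations. For rotations of bounded type, Fr\k{a}czek and Lema\'nczyk proved mild mixing \cite{FL06} and found such flows with minimal self-joinings \cite{FL09b}. Kanigowski and Solomko \cite{KS} showed that, for roofs with one discontinuity, the absolute value of the slope is an isomorphism invariant. Dong and Kanigowski \cite{DK} strengthened this to disjointness, using the criterion of \cite{KLU}. They deduced that over almost every fixed rotation two smooth time changes of the same mean are cohomologous or disjoint, which answers a problem of Ratner. Spectral disjointness over different rotations is studied in \cite{Sh}.

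Less is known over interval exchanges. The flows are not partially rigid \cite{FL09a}. For typical bases and piecewise linear roofs, they are not isomorphic to their inverses \cite{BF}, and their integer rescalings are spectrally disjoint \cite{BK}; see \cite{BU} for rescalings of smooth flows. These results do not decide when two given flows are isomorphic.

Let $T\colon I\to I$ be an interval exchange with an irreducible permutation. We always assume that its suspension has genus $\gen\ge2$ and no removable singularities. If there are $\kappa$ cone points, then $T$ exchanges $2\gen+\kappa-1$ intervals. A function on $I$ is \emph{piecewise $C^2$} if it extends to a $C^2$ function on the closure of each exchanged interval. A \emph{von Neumann roof} is a piecewise $C^2$ function $f$ with $\inf f>0$ and non-zero \emph{slope}
$$A_f=\int_I f'(x)\,dx .$$
For $B\subset I$, let $T_B$ be the induced map and $f_B$ the induced roof. Coboundaries are understood with measurable transfer functions.

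In Section~\ref{sec:def} we define a set $\cD$ of interval exchanges. It has full Lebesgue measure for every permutation as above, is invariant under rescaling of $I$, and does not depend on the roofs.

\begin{tw}\label{main}
Let $T\colon I\to I$ and $R\colon I'\to I'$ belong to $\cD$. Let $\cT$ and $\cR$ be the special flows over them under von Neumann roofs $f$ and $g$, with the intervals scaled so that $\int_If=\int_{I'}g=1$.
\begin{enumerate}[(1)]
\item Every ergodic joining of $\cT$ and $\cR$ is the product measure or the graph of an isomorphism. The flow $\cT$ has minimal self-joinings.
\item The flows are isomorphic if and only if there are a set $B\subset I$ of positive measure and an isometry $\sigma(x)=\pm x+x_0$ with $\sigma B\subset I'$ such that
$$\sigma\circ T_B=R_{\sigma B}\circ\sigma\quad\text{and}\quad f_B-g_{\sigma B}\circ\sigma\ \text{ is a coboundary for }T_B .$$
In that case $|A_f|=|A_g|$, the suspensions have the same genus and cone angles, and the translations of $T$ and of $R$ generate the same subgroup of $\R$.
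\item If $T$ has one singularity ($\kappa=1$), the set $B$ in (2) can be taken to be an interval.
\end{enumerate}
\end{tw}

Over a fixed base the answer is explicit for any number of singularities. The next theorem solves Ratner's problem, in the form considered in \cite{DK}, in every genus $\gen\geq2$.

\begin{tw}\label{fixed}
Let $T\in\cD$ and let $f,g$ be von Neumann roofs over $T$, with arbitrary integrals. Then either $f-g$ is a coboundary or the two special flows are disjoint. The piecewise $C^2$ functions modulo coboundaries form a vector space of dimension $\gen+\kappa$, and the isomorphism classes of von Neumann flows over $T$ are parametrized by an open subset of this space.
\end{tw}

\paragraph{Idea of the proof.}
On the torus, two nearby orbits that straddle the discontinuity only acquire a lag, and one can keep following them. In higher genus they go different ways. We therefore compare each orbit with itself, one almost closed loop later.

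Renormalize the surface by a large factor $N$. The time needed to travel once around a given loop is, up to $o(1)$, an affine function of the starting point, with gradient proportional to the slope. A non-product joining must respect these times. This is Ratner's extra invariance argument, applied to the return times whose distribution was used in \cite{FL04,FL09a}. Two loops give two such functions, which serve as coordinates on almost all of the renormalized surface. Hence the renormalized joinings converge to a finite correspondence between two translation surfaces, and for generic limits this is an isomorphism.

A Diophantine property of the periods then shows that the isomorphisms found at different scales agree on homology. It follows that the joining is linear in the transverse direction.

\section{Basic definitions}\label{sec:def}

Birkhoff sums are denoted by $\varphi^{(n)}$, $n\in\Z$. The letter $C$ stands for constants independent of the scale $N$ and of the indices $j,k$.

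\subsection{Typical surfaces}

Let $M$ be a translation surface of area one and genus $\gen\ge2$, with set of cone points $\Sigma$ and no marked points. Let $V_t$ and $H_t$ be its vertical and horizontal flows, and let $\hor(\gamma)$, $\ver(\gamma)$ be the periods of a homology class $\gamma$. A point is \emph{regular} if its vertical orbit avoids $\Sigma$.

For $N>0$, let $M^N$ be $M$ with horizontal lengths multiplied by $N$ and vertical lengths divided by $N$. We call $N$ the \emph{level}. Let $d_N$ be the metric of $M^N$, and put $d=d_1$. Let $\|\gamma\|_N$ be the stable norm, that is, the infimum of the lengths in $M^N$ of real cycles representing $\gamma$. On compact subsets of a stratum it is comparable to the Hodge norm. Periods always refer to $M$ itself.

A \emph{standard segment} is a horizontal segment $I$, issuing to the right from a cone point, whose return map $T$ exchanges $2\gen+\kappa-1$ intervals. Every interval exchange considered here arises in this way. The surface is a union of rectangles over the exchanged intervals. Their vertical sides are bounded pieces of separatrices, and their heights form a step function $h$. The first return loops are a basis of $H_1(M\setminus\Sigma;\Z)$. Thus step functions on $I$ are identified with classes in $H^1(M\setminus\Sigma;\R)$.

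We call $M$ \emph{typical} if it has no vertical saddle connections and satisfies the following conditions, where (T2) and (T3) are required for every standard segment.
\begin{itemize}
\item[(T1)] The orbit $(M^{e^t})_{t\ge0}$ equidistributes for the Masur--Veech probability measure of its component of the stratum.
\item[(T2)] There is $\theta\in(0,1)$ such that $\sup|\varphi^{(n)}|=O(|n|^\theta)$ for every $\varphi$ of bounded variation and zero mean.
\item[(T3)] Every piecewise $C^2$ function $\varphi$ with $\int\varphi'=0$ is cohomologous to a step function. There is a $\gen$-dimensional subspace $E^s\subset H^1(M;\R)$ consisting of coboundaries, and the Hodge norm in $M^N$ of any class in $H^1(M;\R)\setminus E^s$ tends to infinity with $N$.
\item[(T4)] Let $\mathcal K$ be a compact subset of the stratum and let $\eps>0$ be rational. For all large $N$ with $M^N\in\mathcal K$, every $\gamma\in H_1(M;\Z)$ with $0<\|\gamma\|_N\le N^\eps$ satisfies $|\ver(\gamma)|\ge N^{1-(2\gen+1)\eps}$.
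\end{itemize}

Almost every surface is typical. Condition (T1) follows from \cite{Ma,Ve}. For (T2) see \cite{Zo97} and \cite[\S2]{MMY}. Condition (T3) combines \cite[Theorems A, B and \S2]{MMY}, Oseledets' theorem and the non-vanishing of the Kontsevich--Zorich exponents \cite{Fo}.

For (T4), work in finitely many period charts. There are $O(e^{2\gen\eps n})$ integer classes of norm at most $Ce^{\eps n}$. Each non-zero one has vertical period at most $Ce^{-(2\gen+1)\eps n}$ in absolute value on a set of surfaces of measure $O(e^{-(2\gen+1)\eps n})$. The Borel--Cantelli lemma at the levels $e^n$ gives (T4).

Let $\cD$ be the set of return maps of typical surfaces to standard segments. It has full measure by Fubini's theorem. It is invariant under rescaling, since $M^\lambda$ is typical whenever $M$ is.

\subsection{Von Neumann flows}

Let $T\in\cD$ come from a typical surface $M$, and let $f$ be a von Neumann roof with $\int f=1$. We identify the point $(x,u)$ under the graph of $f$ with $V_{uh(x)/f(x)}x\in M$. The special flow $\cT=(T_t)$ becomes a time change of $V_t$. It preserves a probability measure $\mu$ whose density with respect to area is bounded above and below. It is ergodic and has no periodic orbits. The map $(t,z)\mapsto T_tz$ is continuous at $(t,z)$ whenever $z$ is regular. By (T2) applied to $f-h$,
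\begin{equation}\label{time}
T_\tau z=V_{\tau+O(1+|\tau|^\theta)}z .
\end{equation}

Let $z=(x,u)$ and $T_\tau z=(T^nx,u')$. We call $(z,\delta,\tau)$ \emph{uncut} if, for each $k$ between $0$ and $n$, the map $T^k$ is a translation on $[x,x+\delta]$ and sends it into one exchanged interval. Two facts are immediate.
\begin{itemize}
\item[(U1)] Given $\tau_0$, there are at most $C(\tau_0+1)$ points of $I$ such that $(z,\delta,\tau)$ is uncut whenever $|\tau|\le\tau_0$ and $x$ is farther than $|\delta|$ from all of them. In particular, the set of $z$ for which $(z,\delta,\tau)$ is cut has measure at most $C|\delta|(|\tau|+1)$.
\item[(U2)] Fix $r>0$. If $N$ is large and the rectangle of width $\delta$ along the orbit segment from $z$ to $T_\tau z$ stays at $d_N$-distance at least $r$ from $\Sigma$, then $(z,\delta,\tau)$ is uncut.
\end{itemize}
For an uncut triple, the lag between the two orbits is $f^{(n)}(x+\delta)-f^{(n)}(x)+O(|\delta|)$. The mean value theorem and (T2), applied to $f'-A_ff$, give the \emph{shear formula}
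\begin{equation}\label{shear}
T_\tau H_\delta z=T_{-A_f\delta\tau+e}\,H_\delta T_\tau z,\qquad |e|\le C|\delta|(1+|\tau|^\theta).
\end{equation}
We only use it when $\delta\to0$ and $\delta\tau$ is bounded, so that $e\to0$.

For the second flow $\cR=(R_t)$ we write $M'$, $\Sigma'$, $\mu'$, and we take the same $\theta$ for both flows.

\subsection{Limit surfaces}

Let $M_*$ be a translation surface and $U\subset M_*\setminus\Sigma$ a closed embedded rectangle with flat coordinates $(a,b)$, where $a$ is horizontal. A \emph{loop over $U$} is a vector $(\eta,t)\ne0$ such that $V_tz=H_\eta z$ for all $z\in U$, both segments avoiding $\Sigma$. It defines a class in $H_1(M_*\setminus\Sigma;\Z)$. Rectangles and loops persist on nearby surfaces. We call $M_*$ \emph{generic} if:
\begin{itemize}
\item[(G1)] its vertical flow has no saddle connections and is uniquely ergodic;
\item[(G2)] the class $\hor\in H^1(M_*;\R)$ is not an eigenvector of any non-scalar endomorphism of $H^1(M_*;\Q)$;
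\item[(G3)] for every $\eps>0$, some rectangle of area greater than $1-\eps$ carries two linearly independent loops with $|t|<\eps$.
\end{itemize}

\begin{lm}\label{generic}
Almost every surface is generic. On a generic surface $\hor$ is injective on rational homology. A generic surface is \emph{primitive}: it is not a translation cover of degree greater than one. In particular it has no non-trivial translation automorphisms.
\end{lm}

\begin{proof}
Condition (G1) holds almost everywhere by \cite{Ma,Ve}. Condition (G2) excludes countably many proper subspaces.

Every component of a stratum contains a surface made of one horizontal cylinder \cite{KZ,Zo08}. The lengths of its horizontal saddle connections and its twist can be chosen freely. Make the circumference and the height equal to $1$. Give one saddle connection length close to $1$, and put its top copy directly above its bottom copy. Then a rectangle of area greater than $1-\eps$ carries the loops $(0,1)$ and $(1,0)$. On an open set of nearby surfaces it carries two independent loops with $|t|<2$. For almost every $M_*$, the surface $M_*^{1/N}$ lies in this open set for arbitrarily large $N$. In $M_*$ these loops have $|t|<2/N$. This proves (G3).

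If $\hor$ vanished on a non-zero rational class, a rational endomorphism of rank one would kill $\hor$, contrary to (G2). A translation cover of degree greater than one lowers the genus, since $\gen\ge2$. It therefore kills a non-zero rational class, on which $\hor$ vanishes.
\end{proof}

A sequence $N_j\to\infty$ is \emph{admissible} if $M^{N_j}\to M_*$ and $M'^{N_j}\to M'_*$ with both limits generic. The convergence is realized by homeomorphisms $M^{N_j}\to M_*$ that are affine on the triangles of a triangulation by saddle connections, with derivatives tending to the identity. We use them to view points of $M$ as points of $M_*$. For a rectangle $U\subset M_*$, we write $U_j$ for its isometric copy in $M^{N_j}$. We often abbreviate $N_j$ to $N$.

\begin{lm}\label{levels}
For every $\eps\in(0,1)$ there is a sequence $N_k\to\infty$ with $N_k\le N_{k+1}\le N_k^{1+\eps}$, every subsequence of which has an admissible subsequence.
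\end{lm}

\begin{proof}
In the components of $M$ and $M'$, choose compact sets of generic surfaces of measure greater than $3/4$. Put $t_k=(1+\eps/3)^k$. Fix neighbourhoods of the two sets. By (T1), for large $k$ each orbit spends more than $3/4$ of $[t_k,t_{k+1}]$ in the corresponding neighbourhood. So we can choose $\log N_k\in[t_k,t_{k+1}]$ such that both surfaces approach the compact sets.
\end{proof}

\section{Main propositions}

\subsection{Thin sets and vertical shifts}

The first lemma is known in substance; part (b) is the absence of partial rigidity from \cite{FL09a}. We include the short proof.

\begin{lm}\label{wm}
(a) The flow $\cT$ is weakly mixing.

(b) If $\inf_j\mu(B_j)>0$ and $\sup_{z\in B_j}d(T_{s_j}z,z)\to0$, then $s_j\to0$.
\end{lm}

\begin{proof}
(a) Let $F\circ T_t=e^{i\lambda t}F$ with $|F|=1$. Apply \eqref{shear} with $\tau=N$ and $\delta=\eta/N$. For small $\eta$ it holds on a set of measure at least $1/2$. Since $F\circ H_\delta\to F$ in measure, we get $e^{i\lambda A_f\eta}=1$ for all small $\eta$. Hence $\lambda=0$.

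(b) We may assume that all $B_j$ lie in one compact set of regular points. A finite non-zero limit point of $(s_j)$ would give a periodic orbit. Suppose $|s_j|\to\infty$. By (U1), for a small fixed $\eta>0$, the points $z\in B_j$ with $(z,\eta/|s_j|,s_j)$ uncut form a set of area at least some $\beta>0$. This set has density at least $\beta$ in some horizontal segment of length $\eta/|s_j|$. So it contains points $z_j$ and $H_{\zeta_j/|s_j|}z_j$ with $\beta\eta/2\le\zeta_j\le\eta$. Passing to a limit in \eqref{shear}, we obtain a regular point $z$ with $T_{A_f\zeta}z=z$ and $\zeta>0$. This is impossible.
\end{proof}

Call a set of pairs of regular points in $M\times M'$ \emph{thin} if it never contains both $(z,z')$ and $(T_pz,R_{p'}z')$ with $p\ne p'$. For $\cR=\cT$, the diagonal over any set of regular points is thin. The next lemma is Ratner's extra invariance argument \cite{Ra83}.

\begin{lm}\label{thin}
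Let $\rho$ be an ergodic joining of $\cT$ and $\cR$ other than the product. The set $G_\rho$ of pairs of regular points that are generic for $\rho$ is thin and has full measure.
\end{lm}

\begin{proof}
The set $G_\rho$ has full measure and is invariant under $T_t\times R_t$. Suppose that $(z,z')$ and $(z,R_pz')$ both belong to it, with $p\ne0$. The map $\mathrm{id}\times R_p$ is continuous $\rho$-almost everywhere, so the second pair is generic for $(\mathrm{id}\times R_p)_*\rho$. Hence $\rho$ is invariant under $\mathrm{id}\times R_p$. Since $R_p$ is ergodic by Lemma~\ref{wm}, $\rho$ is the product.
\end{proof}

Two points that are close at level $N$ may still differ by a long time shift. The next proposition rules this out for orbits that stay near a thin set.

\begin{pr}\label{shift}
Let $M^{N_j}\to M_*$, and let $r>0$ be less than half the length of the shortest saddle connection of $M_*$. Every sufficiently small $\eps>0$ has the following property. Let $K\subset M\times M$ be compact and thin for $(\cT,\cT)$. Let $z_j$ be regular points with $d_{N_j}(z_j,\Sigma)>r$, and let
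$$\tilde z_j=T_{s_j}H_{\delta_j}z_j,\qquad |\delta_j|\le\eps/N_j,\quad |s_j|\le\eps N_j .$$
Suppose that $(T_\tau z_j,T_\tau\tilde z_j)$ lies within $o(1)$ of $K$ for at least half of the times $\tau\in[0,rN_j/4]$. Then $(s_j)$ is bounded.
\end{pr}

\begin{proof}
Suppose that $|s_j|\to\infty$ along a subsequence, and drop the index $j$. Call a time $\tau$ as in the hypothesis \emph{good}. The $d_N$-ball of radius $r$ around $z$ is an embedded Euclidean disc. Therefore the base points $x_i\in I$ of the orbit segment $\{T_\tau z:0\le\tau\le rN/4\}$ are $r/(2N)$-separated. At least $c_0N$ of them lie below a good time, where $c_0=r/(8\max f)$.

Let $\beta>0$. Take the points given by (U1) for $\tau_0=2|s|$, and discard the $x_i$ that lie within $2\beta/|s|$ of one of them. We discard at most
$$C|s|\Big(\frac{8\beta N}{r|s|}+1\Big)\le C\Big(\frac{8\beta}{r}+\eps\Big)N$$
points. Fix $\beta$ so that this is less than $c_0N/2$ for all small $\eps$.

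Divide $I$ into at most $2|I||s|/\beta$ intervals of length at most $\beta/|s|$. One of them contains at least $m=c_0\beta N/(4|I||s|)$ of the remaining good base points, and $m\ge2$ if $\eps$ is small. The two extreme ones are at a distance $\eta$ satisfying
$$\beta_1\le\eta|s|\le\beta,\qquad \beta_1=c_0\beta r/(16|I|).$$
The constant $\beta_1$ does not depend on $\eps$.

Let $\tau_1,\tau_2$ be good times above these two points, and put $y_i=T_{\tau_i}z$, $\tilde y_i=T_{\tau_i}\tilde z$. Then $y_2=T_pH_\eta y_1$ with $p$ bounded. By (U2) and \eqref{shear},
$$\tilde y_i=T_{s+e_i}H_\delta y_i,\qquad |e_i|\le|A_f|\eps r/4+o(1).$$
Since $|\delta|\le\eps^2/|s|\le\beta/|s|$, the triple $(H_\delta y_1,\eta,s+e_1)$ is uncut. Applying \eqref{shear} again gives
$$\tilde y_2=T_{p+q}H_\eta\tilde y_1,\qquad q=e_2-e_1-A_f\eta s+o(1).$$
For small $\eps$, the number $q$ is bounded and stays away from $0$. Also $\eta\to0$. Passing to a limit, we find that $K$ contains pairs $(y,\tilde y)$ and $(T_py,T_{p+q}\tilde y)$ with $q\ne0$. This contradicts thinness.
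\end{proof}

With $r$ and $\eps$ as above, put
$$E_j=E_j(r,\eps)=\{(z,\tilde z):d_{N_j}(z,\Sigma)>r,\ d_{N_j}(z,\tilde z)<\eps/2\}.$$
Clearly $(\mu\otimes\mu)(E_j)\le C\eps^2$. An \emph{off-diagonal} joining is the graph of some $T_p$.

\begin{wn}\label{selfj}
If $\lambda$ is an ergodic self-joining of $\cT$ that is neither the product nor off-diagonal, then $\lambda(E_j)\to0$.
\end{wn}

\begin{proof}
Suppose that $\lambda(E_j)\ge\beta>0$ along a subsequence. Choose a compact set $K\subset G_\lambda$ with $\lambda(K)>1-\beta/3$. By the ergodic theorem, for large $j$ there is a pair $(z_j,\tilde z_j)\in E_j\cap K$ whose orbit spends at least half of $[0,rN_j/4]$ in $K$. By \eqref{time} it has the form required in Proposition~\ref{shift}, so $(s_j)$ is bounded. In the limit, a pair $(z,T_pz)$ belongs to $K$ and is thus generic for $\lambda$. Hence $\lambda$ is off-diagonal.
\end{proof}

\subsection{Return times as coordinates}

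Let $M^{N_j}\to M_*$ and let $(\eta,t)$ be a loop over $U\subset M_*$. It persists as a loop $(\eta_j,t_j)\to(\eta,t)$ over $U_j$, with class $\gamma_j\in H_1(M\setminus\Sigma;\Z)$. For $z\in U_j$, define the return time $P_j(z)$ by
$$T_{P_j(z)}z=V_{t_jN_j}z=H_{\eta_j/N_j}z .$$

\begin{lm}\label{period}
There are constants $C_j=\ver(\gamma_j)+O(N_j^\theta)$ such that, uniformly for $z\in U_j$ with coordinates $(a,b)$,
$$P_j(z)=C_j+A_f(ta+\eta b)+o(1).$$
In particular, if $z_j\in U_j$ converge in $M$ to a regular point $z$, and their coordinates converge to $(a,b)$, then
\begin{equation}\label{ret}
T_{C_j}z_j\to T_{-A_f(ta+\eta b)}z .
\end{equation}
\end{lm}

\begin{proof}
By \eqref{time}, $P_j=\ver(\gamma_j)+O(N^\theta)=(t+o(1))N$. The triples below are uncut by (U2). If $\tilde z=H_{\zeta/N}z$ lies in $U_j$, then \eqref{shear} gives
$$T_{P_j(z)}\tilde z=T_{-A_f\zeta t+o(1)}H_{\eta_j/N}\tilde z .$$
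Thus $P_j(\tilde z)=P_j(z)+A_ft\zeta+o(1)$. If $\tilde z=T_{uN}z$ lies on the same vertical segment of $U_j$ as $z$, then
$$T_{P_j(z)}\tilde z=T_{uN}H_{\eta_j/N}z=T_{-A_f\eta u+o(1)}H_{\eta_j/N}\tilde z .$$
Thus $P_j(\tilde z)=P_j(z)+A_f\eta u+o(1)$, while the coordinate $b$ has increased by $u+o(1)$.
\end{proof}

For the rest of this section, $\rho$ is an ergodic joining of $\cT$ and $\cR$ other than the product, and
$$c=A_f/A_g .$$
Until Section~\ref{sec:scales}, $(N_j)$ is an admissible sequence.

Let $K\subset G_\rho$ be compact. Let $U\subset M'_*$ be a rectangle with two independent loops $(\eta^i,t^i)$, $i=1,2$, and let $C^i_j$ be their constants for the flow $\cR$. Put
$$K_j=\{(z,z')\in K: z'\in U_j,\ (T_{C_j^i}z,R_{C^i_j}z')\in K\text{ for }i=1,2\}.$$
Then $1-\rho(K_j)\le3(1-\rho(K))+C(1-\operatorname{area}U)$.

\begin{pr}\label{key}
Let $(z_j,z'_j)$ and $(H_{\zeta_j/N_j}z_j,\tilde z'_j)$ belong to $K_j$, where $\zeta_j\to\zeta$ and $d(z_j',\tilde z'_j)\to0$. Suppose that $(z_j,\zeta_j/N_j,C^i_j)$ is uncut for $i=1,2$. Then the coordinates of $\tilde z'_j$ in $U_j$ minus those of $z'_j$ tend to $(c\zeta,0)$.
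\end{pr}

\begin{proof}
Pass to a subsequence along which all points and coordinates converge, and let $(\Delta a,\Delta b)$ be the limit of the difference. Fix $i$, and let $(y,y')\in K$ be the limit of the image of the first pair at time $C^i_j$. The points $z'_j$ and $\tilde z'_j$ have the same limit in $M'$. So, by \eqref{shear} for $\cT$ and \eqref{ret} for $\cR$, the image of the second pair at time $C_j^i$ tends to
$$\big(T_{-A_f\zeta t^i}\,y,\ R_{-A_g(t^i\Delta a+\eta^i\Delta b)}\,y'\big)\in K .$$
Since $K$ is thin, $t^i\Delta a+\eta^i\Delta b=c\zeta t^i$ for $i=1,2$. The loops are independent, so $(\Delta a,\Delta b)=(c\zeta,0)$.
\end{proof}

\subsection{Joinings are graphs}

Let $\nu_z$, $z\in M$, be the conditional measures of $\rho$ on $M'$. Then
$$\lambda=\int\nu_z\otimes\nu_z\,d\mu(z)$$
is a self-joining of $\cR$. Since $G_\rho$ is thin, $\lambda$-almost every pair that lies on one orbit is a pair of equal points. In this subsection the sets $E_j$ refer to $M'$.

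\begin{pr}\label{finite}
There is $k$ such that almost every $\nu_z$ is uniformly distributed on $k$ points.
\end{pr}

\begin{proof}
The function $\nu_z(\{z'\})$ is invariant, hence constant $\rho$-almost everywhere. It suffices to show that the $\nu_z$ have atoms. Suppose they do not. Then almost no ergodic component of $\lambda$ is off-diagonal.

Choose $K$, $U$ and $r$ so that $K'_j=\{(z,z')\in K_j:d_{N_j}(z',\Sigma')>r\}$ has measure at least $1/2$. Let $\eps$ be small. By Proposition~\ref{key} with $\zeta_j=0$, there is $\eps_0>0$ such that, for large $j$,
$$(z,z'),(z,\tilde z')\in K_j',\quad d(z',\tilde z')<\eps_0\quad\Longrightarrow\quad(z',\tilde z')\in E_j(r,\eps).$$
Partition $M'$ into finitely many sets $B_i$ of positive measure and diameter less than $\eps_0$. Put $W=\sum_i\mu'(B_i)^{-1}\mathbf 1_{B_i\times B_i}$. Writing $K'_{j,z}$ for the fibre of $K'_j$ over $z$, the Cauchy--Schwarz inequality gives
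$$\int_{E_j}W\,d\lambda\ge\int\sum_i\frac{\nu_z(K'_{j,z}\cap B_i)^2}{\mu'(B_i)}\,d\mu(z)\ge\int\nu_z(K'_{j,z})^2\,d\mu(z)\ge\frac14 .$$

By Corollary~\ref{selfj} and dominated convergence, the non-product components of $\lambda$ contribute $o(1)$ to the left side. The product component contributes at most $\sum_i\sup_Q\mu'(B_i\cap Q)$, where $Q$ runs over the embedded squares of side $\eps$ in $M'^{N_j}$. These squares are uniformly asymptotically invariant under each fixed $R_\tau$. The mean ergodic theorem therefore gives
$$\mu'(B_i\cap Q)\le\mu'(B_i)\mu'(Q)+o(1)\le C\eps^2\mu'(B_i)+o(1).$$
Hence $1/4\le C\eps^2$, with $C$ independent of $\eps$. This is false for small $\eps$.
\end{proof}

\begin{pr}\label{limit}
The joining $\rho$ is the graph of an isomorphism $S$, and $c=\pm1$. There is a unique affine homeomorphism $\Phi\colon M_*\to M'_*$ with derivative $\operatorname{diag}(c,1)$. If $\Phi_j\colon M\to M'$ are the piecewise affine homeomorphisms corresponding to $\Phi$, then $d_{N_j}(Sz,\Phi_jz)\to0$ in measure.
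\end{pr}

Here $\Phi_j$ is defined using a triangulation of $M_*$ and its image under $\Phi$.

\begin{proof}
Let $\phi(z)\in\Sym^k(M')$ be the support of $\nu_z$. We give symmetric products the metric of best matching.

\emph{Step 1: approximate equivariance.} For fixed $\zeta$ and $t$ we claim that, in measure,
\begin{equation}\label{equiv}
d_N\big(\phi(H_{\zeta/N}z),H_{c\zeta/N}\phi(z)\big)\to0,\qquad d_N\big(\phi(V_{tN}z),V_{tN}\phi(z)\big)\to0 .
\end{equation}
The second statement follows from the invariance of $\rho$ and \eqref{time}.

For the first, note that $d(\phi(H_{\zeta/N}z),\phi(z))\to0$ in measure, because $\phi$ is measurable. Match the points of these two fibres accordingly. Given $\eps>0$, take $U\subset M'_*$ from (G3) and $K$ with $\rho(K)>1-\eps$. Outside a set of $z$ of measure at most $Ck(1+|\zeta|)\eps+o(1)$, all $2k$ pairs over $z$ and $H_{\zeta/N}z$ lie in $K_j$, and the triples $(z,\zeta/N,C^i_j)$ are uncut. The last assertion uses (U1) and $|t^i|<\eps$. Now apply Proposition~\ref{key} and let $\eps\to0$.

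\emph{Step 2: the limit map.} View $\phi$ as a map $\phi_j\colon M_*\to\Sym^k(M'_*)$. Work in translation charts of $M^{N_j}$ converging to a chart of $M_*$. By \eqref{equiv}, for each small vector $v$ the mean distance between $\phi_j(y+v)$ and $\phi_j(y)$ is at most $C|v|+o(1)$. Averaging over $v$ and applying the Kolmogorov--Riesz theorem, we find a subsequence converging in measure to a map $\phi_*$. The points of $\phi_*(y)$ have an absolutely continuous distribution. For all $\zeta$ and $t$,
$$\phi_*\circ H_\zeta=H_{c\zeta}\circ\phi_*,\qquad\phi_*\circ V_t=V_t\circ\phi_*\qquad\text{almost everywhere.}$$
For every Lipschitz function $F$, the function $F\circ\phi_*$ thus has distributional derivatives bounded by $C\operatorname{Lip}(F)$. So we may take $\phi_*$ to be Lipschitz.

\emph{Step 3: a common cover.} Let $M''$ be $M'_*$ with the horizontal coordinate divided by $c$. Let $E$ consist of the cone points of $M_*$ and the points $y$ for which $\phi_*(y)$ contains a cone point. This is a closed null set. Off $E$, the points of $\phi_*(y)\subset M''$ move by the same translation as $y$.

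Take $y_1\in M_*$ and $y_1'\in\phi_*(y_1)$. Let $w$ and $w'$ be the local developing maps centred at these points. For $y$ near $y_1$, consider the sum of $|w'(y')-w(y)|$ over the points $y'\in\phi_*(y)$ near $y'_1$, counted with multiplicity. This function is Lipschitz, is locally constant off $E$, and vanishes at $y_1$. Hence it vanishes identically. So these $y'$ are not cone points when $y\ne y_1$, and $E$ is finite.

Consequently $\{(y,y'):y\notin E,\ y'\in\phi_*(y)\}$ is a finite unbranched cover of $M_*\setminus E$. Each of its components completes to a closed translation surface $Z$, with translation covers $\pi\colon Z\to M_*$ and $\pi''\colon Z\to M''$.

\emph{Step 4: the cover is trivial.} This is a case of M\"oller's theorem on the uniqueness of the primitive quotient \cite{Mo}, and we give the argument. By Lemma~\ref{generic}, the kernels of $\pi_*$ and $\pi''_*$ in $H_1(Z;\Q)$ both equal the kernel of $\hor$. Let $\Omega$ be the space of holomorphic one-forms on $Z$ whose periods vanish on this kernel. It is the pullback of the space of holomorphic forms on $M_*$, and also of that on $M''$.

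The period lattices of $M_*$ and $M''$ in $\Omega^*$ are commensurable, so they generate a lattice $\Gamma$. For suitable base points, the Abel--Jacobi maps of the two surfaces to $\Omega^*/\Gamma$ agree on $Z$. Thus both surfaces are translation covers of the normalization of one image curve. Both are primitive, so both covers have degree one. Hence $Z$ is the graph of a translation isomorphism $M_*\to M''$.

There is only one such isomorphism, by Lemma~\ref{generic}. It gives the map $\Phi$, and comparing areas gives $|c|=1$. We have shown that $\phi_*(y)$ is the point $\Phi(y)$ taken $k$ times. The limit is unique, so the whole sequence $\phi_j$ converges.

\emph{Step 5: $k=1$.} By Step 4, $\liminf\lambda(E_j(r,\eps))\ge1-Cr^2$. By Corollary~\ref{selfj}, the off-diagonal components of $\lambda$ have total mass at least $1-Cr^2-C\eps^2$. Letting $\eps$ and $r$ tend to $0$, we see that $\lambda$ is carried by pairs on one orbit, hence by the diagonal. So $k=1$ and $\rho$ is a graph over $M$. By symmetry it is also a graph over $M'$.
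\end{proof}

We choose $S$ so that $ST_t=R_tS$ for all $t$ on an invariant set of full measure. A \emph{Luzin set} will mean a compact subset $K_0$ of this set on which $S$ is continuous and over which the graph of $S$ lies in $G_\rho$. There are Luzin sets of measure arbitrarily close to one.

A loop $(\eta,t)$ over $U\subset M_*$ corresponds to the loop $(c\eta,t)$ over $\Phi(U)$, where we use the coordinates $(ca,b)$. Since $cA_g=A_f$, the linear terms of the two return times in Lemma~\ref{period} agree. So do the constants:

\begin{pr}\label{match}
If $C_j$ and $C'_j$ are the constants of corresponding loops for $\cT$ and $\cR$, then $C_j-C_j'\to0$.
\end{pr}

\begin{proof}
Let $K_0$ be a Luzin set of measure close to one. By Proposition~\ref{limit}, there are sets $B_j\subset U_j\cap K_0\cap T_{-C_j}K_0$, of measure bounded below, on which $Sz$ lies in $\Phi(U)_j$ and has coordinates $(ca,b)+o(1)$.

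Let $z_j\in B_j$ converge to $z$, with coordinates tending to $(a,b)$, and put $\ell=A_f(ta+\eta b)$. By \eqref{ret} for $\cT$ and the continuity of $S$ on $K_0$,
$$R_{C_j}Sz_j=ST_{C_j}z_j\to ST_{-\ell}z=R_{-\ell}Sz .$$
By \eqref{ret} for $\cR$, also $R_{C'_j}Sz_j\to R_{-\ell}Sz$. By compactness, $d(R_{C_j-C_j'}y,y)\to0$ uniformly for $y\in R_{C'_j}SB_j$. Now apply Lemma~\ref{wm}(b).
\end{proof}

\subsection{Comparing different scales}\label{sec:scales}

Fix $\theta'\in(\theta,1)$ and a rational $\eps>0$ with $\theta'+3\eps<1-4(2\gen+1)\eps$. The two surfaces have the same genus by Proposition~\ref{limit}. Let $(N_k)$ be given by Lemma~\ref{levels}. By (T4) for $M'$ with exponent $4\eps$, the following holds for every fixed $C$ and all large $k$:
\begin{equation}\label{small}
\gamma'\in H_1(M';\Z),\quad\|\gamma'\|_{N_k}\le CN_k^{3\eps},\quad|\ver(\gamma')|\le CN_k^{\theta'+3\eps}\ \Longrightarrow\ \gamma'=0 .
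\end{equation}

\begin{pr}\label{homology}
For large $k$ there are homeomorphisms $\Phi_k\colon M\to M'$, affine between triangulations by saddle connections, whose derivatives as maps $M^{N_k}\to M'^{N_k}$ tend to $\operatorname{diag}(c,1)$. They all induce the same isomorphism $L\colon H_1(M;\Z)\to H_1(M';\Z)$. For every $\gamma$,
$$\hor(L\gamma)=c\hor(\gamma),\qquad|\ver(L\gamma)-\ver(\gamma)|\le N_k^{\theta'}\|\gamma\|_{N_k}.$$
\end{pr}

\begin{proof}
Consider first an admissible sequence. By (G1), the first return loops to a standard segment of $M_*$ span its homology, and each is a loop over a small rectangle. Lemma~\ref{period} and Proposition~\ref{match} therefore give
$$|\ver((\Phi_j)_*\gamma)-\ver(\gamma)|\le CN_j^\theta\|\gamma\|_{N_j}.$$
Every subsequence of $(N_k)$ has an admissible subsequence. So for all large $k$ there is $\Phi_k$ with the stated derivative such that $L_k=(\Phi_k)_*$ satisfies the stated bound on vertical periods.

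The surfaces $M^{N_k}$ stay in a compact set. Hence $H_1(M;\Z)$ has a basis bounded in the norm $\|\cdot\|_{N_{k+1}}$, uniformly in $k$. For $\gamma$ in this basis, $\|\gamma\|_{N_k}\le CN_k^\eps$. The class $\gamma'=L_{k+1}\gamma-L_k\gamma$ then satisfies $\|\gamma'\|_{N_k}\le CN_k^\eps$ and $|\ver(\gamma')|\le CN_k^{\theta'+\eps}$. By \eqref{small}, $L_{k+1}=L_k$ for large $k$.

Finally, for fixed $\gamma$ the bound on the derivative gives
$$N_k|\hor(L\gamma)-c\hor(\gamma)|=o(\|\gamma\|_{N_k})=o(N_k).$$
So $\hor(L\gamma)=c\hor(\gamma)$.
\end{proof}

So far the information at each scale holds only in measure. The next proposition holds at all large scales for one pair of points.

\begin{pr}\label{connect}
For almost every pair $z,z_1\in M$ and all large $k$, there are $\tau,\tau_1\in[0,N_k^{1+\eps}]$, $|\delta|,|\delta'|\le1/N_k$ and $|s|\le N_k^\theta$ such that
$$T_{\tau_1}z_1=H_\delta T_\tau z,\qquad R_{\tau_1}Sz_1=R_sH_{\delta'}R_\tau Sz .$$
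\end{pr}

\begin{proof}
Take a Luzin set $K_0$ of measure greater than $0.999$. By Egorov's theorem there are $\tau_0$ and $K_1\subset K_0$, with $\mu(K_1)>0.99$, such that the orbit of each point of $K_1$ spends at least $90\%$ of $[0,\tau]$ in $K_0$ for all $\tau\ge\tau_0$. Let $z,z_1$ be regular points, with regular images, whose orbits visit $K_0$ and $K_1$ with the right frequencies. Suppose the conclusion fails for infinitely many $k$. Then it fails along an admissible sequence $(N_j)$.

Choose $U\subset M'_*$ by (G3), with area greater than $0.999$ and $|t^i|<1$. Form $K_j$ from the graph of $S$ over $K_0$, and let $r$ be small. Call $y\in M$ \emph{good} if
\begin{itemize}
\item $y\in K_1$, $(y,Sy)\in K_j$ and $d_N(Sy,\Sigma')>r$;
\item the segment $\{V_{tN}y:|t|\le2\}$ stays at $d_N$-distance greater than $r$ from $\Sigma$.
\end{itemize}
Orbit segments of duration $N^{1+\eps}$ equidistribute in $M_*$ and $M'_*$ by (G1) and \eqref{time}. Also $C^i_j=O(N)$. Hence, for small $r$ and large $j$, the orbits of $z$ and $z_1$ are both good for at least $90\%$ of $[0,N^{1+\eps}]$.

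Cover all but $1\%$ of $M_*$ by disjoint squares of side at most $\eta$, away from $\Sigma$. For each orbit, the squares in which it is good for less than $2/3$ of its time have total area at most $0.3+o(1)$. So some square is crossed by both orbits along segments that are each at least $60\%$ good. The horizontal projection between these segments multiplies time by $1+o(1)$. It therefore matches two good points. Letting $\eta\to0$ slowly, we obtain good points
$$y=T_\tau z,\qquad\tilde y=T_{\tau_1}z_1=H_\delta y,\qquad\delta=o(1/N).$$

Both points lie in $K_0$, so $d(Sy,S\tilde y)\to0$. By (U2), Proposition~\ref{key} applies with $\zeta=0$. It gives $S\tilde y=R_sH_{\delta'}Sy$ with $\delta'=o(1/N)$ and $s=o(N)$.

By \eqref{shear}, $d(T_uy,T_u\tilde y)\to0$ uniformly for $u\in[0,rN/4]$. For at least $80\%$ of these $u$, both points lie in $K_0$. At such times $(R_uSy,R_uS\tilde y)$ is within $o(1)$ of the diagonal over $S(K_0)$, which is compact and thin. By Proposition~\ref{shift} for $\cR$, the shifts $s$ are bounded. So the conclusion holds for large $j$, a contradiction.
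\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{fixed}}

\begin{proof}[Proof of Theorem \ref{fixed}]
Scale $I$ so that $\int f=1$, and let $M$ be a typical suspension of $T$. After normalization, the flow under $g$ lives on $M'=M^l$, where $l=1/\int g$. Suppose the flows are not disjoint. Take an ergodic joining other than the product and an admissible sequence. Then $M'_*=M_*^l$.

Proposition~\ref{limit} gives an affine self-homeomorphism $\Phi$ of $M_*$ with derivative $\operatorname{diag}(c/l,l)$. The class $\hor$ is an eigenvector of $\Phi^*$. By (G2), $\Phi^*$ is scalar, hence equal to $\pm\mathrm{Id}$. Its eigenvalue on $\ver$ is $l>0$, so $l=1$ and $c=1$. Then $\Phi$ is a translation automorphism, hence the identity. Thus
\begin{equation}\label{same}
\textstyle\int f=\int g,\qquad A_f=A_g,\qquad d_{N_j}(Sz,z)\to0\ \text{ in measure.}
\end{equation}

By (T3), $f-g=\chi+\psi\circ T-\psi$ with $\chi$ a step function. Take a loop over a rectangle $U\subset M_*$. For $z\in U_j$ with base point $x$, the two return times are $f^{(n)}(x)+o(1)$ and $g^{(n)}(x)+o(1)$, where $T^nx=x+\eta_j/N_j$. By Lemma~\ref{period} and Proposition~\ref{match}, their difference tends to zero. Hence
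$$\chi(\gamma_j)+\psi(x+\eta_j/N_j)-\psi(x)\to0$$
uniformly on a set of $x$ of measure bounded below. Since $\psi$ is measurable, $\chi(\gamma_j)\to0$.

Apply this to the first return loops of $M_*$, which form a basis of $H_1(M_*\setminus\Sigma;\Z)$. We see that $\chi$, transported to $M_*$, tends to $0$. Its values on small circles around the cone points do not depend on $j$, up to order, so they vanish. Thus $\chi\in H^1(M;\R)$, and its Hodge norm in $M^{N_j}$ tends to $0$. By (T3), $\chi\in E^s$, and $f-g$ is a coboundary.

It remains to count dimensions. The last argument also shows that a step function which is a coboundary lies in $E^s$. A piecewise $C^2$ function of non-zero slope is not a coboundary. Otherwise, adding a small multiple of it to $f$ would give an isomorphic flow with a different slope, contrary to \eqref{same}. By (T3), the quotient by coboundaries therefore has dimension
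$$1+(2\gen+\kappa-1)-\gen=\gen+\kappa .$$
The classes of von Neumann roofs form an open subset of it. Cohomologous roofs give isomorphic flows, and non-cohomologous ones give disjoint flows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Part (1).} Admissible sequences exist by Lemma~\ref{levels}, so the first statement is Proposition~\ref{limit}. Let $\rho$ be an ergodic self-joining of $\cT$ other than the product. By \eqref{same}, $\rho(E_j)$ does not tend to $0$ when $r$ is small. By Corollary~\ref{selfj}, $\rho$ is off-diagonal.

\medskip
\emph{Part (2).} The condition is sufficient, because the flows are the special flows over $T_B$ and $R_{\sigma B}$ under the induced roofs.

Conversely, let $S$ be an isomorphism, and apply Section 3 to its graph. Proposition~\ref{limit} gives $|A_f|=|A_g|$ and the equality of the genera and cone angles. The translations of $T$ are, up to sign, the horizontal periods of the first return loops. They therefore generate the group $\Lambda=\hor(H_1(M;\Z))$. By Proposition~\ref{homology}, the translations of $R$ generate the same group.

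Let $z,z_1$ be as in Proposition~\ref{connect}, and write $\delta_k,\delta'_k$ for the displacements at level $N_k$. Define a path $\alpha_k$ from $z$ to $z_1$: flow for time $\tau$, move horizontally by $\delta_k$, and flow back for time $\tau_1$. Define a path $\alpha'_k$ from $Sz$ to $Sz_1$ in the same way, with $\delta_k'$ and with the additional flow time $s$. Consider the cycles
$$\beta_k=\alpha_{k+1}-\alpha_k,\qquad\beta'_k=\alpha'_{k+1}-\alpha'_k .$$
All the flow times involved are at most $N_k^{1+3\eps}$, so both cycles have norm at most $CN_k^{3\eps}$ at level $N_k$. Their flow times agree apart from the shifts $s$. By \eqref{time},
$$|\ver(\beta_k')-\ver(\beta_k)|\le CN_k^{\theta+3\eps}.$$
Proposition~\ref{homology} and \eqref{small} now give $\beta'_k=L\beta_k$ for large $k$. Taking horizontal periods,
$$\delta'_{k+1}-\delta'_k=c(\delta_{k+1}-\delta_k).$$
So $\delta'_k-c\delta_k$ is eventually constant. It tends to zero, hence $\delta'_k=c\delta_k$ for large $k$.

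Let $x(\cdot)$ denote the base coordinate. Closing up the two paths through $I$ and $I'$, we get
$$x(Sz_1)-x(Sz)\equiv\delta'_k=c\delta_k\equiv c\,(x(z_1)-x(z))\pmod\Lambda .$$
Thus $x(Sz)-cx(z)$ takes only countably many values on a set of full measure. By Fubini's theorem there are $x_0$, a set $B\subset I$ of positive measure and a bounded measurable function $p$ such that
\begin{equation}\label{form}
S(x,0)=R_{p(x)}(\sigma x,0)\quad\text{for }x\in B,\qquad\sigma x=cx+x_0 .
\end{equation}
Shrink $B$ to a positive measure subset of a short interval, so that $f_B$ and $g_{\sigma B}$ exceed $4\sup|p|$. By \eqref{form}, $S$ matches the visits of an orbit to $B$ bijectively with the visits of its image to $\sigma B$. By the choice of $B$, it preserves their order. Hence $\sigma\circ T_B=R_{\sigma B}\circ\sigma$, and
$$g_{\sigma B}\circ\sigma=f_B+p-p\circ T_B .$$

\medskip
\emph{Part (3).} Suppose that $\kappa=1$ and the flows are isomorphic. Fix one of the maps $\Phi_k$ of Proposition~\ref{homology}. Every saddle connection is now a closed curve, so $\Phi_k$ multiplies the horizontal period of each edge of the triangulation by exactly $c$. Being affine on triangles, it pulls $dx$ back to $c\,dx$. So it maps vertical leaves to vertical leaves, preserving their direction and the transverse measure.

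Let $J\subset I$ be a short standard segment, obtained by Rauzy--Veech induction. Slide $\Phi_k(J)$ along the leaves to a horizontal segment $J'$ issuing from the cone point of $M'$. This gives an isometry $\sigma\colon J\to J'$ conjugating the return maps.

If $J$ is short enough, the interior of $J'$ misses the vertical sides of the rectangles over $I'$. The open strips over the exchanged intervals of $J'$ then miss these sides as well, because they contain no cone points. In particular $J'$ lies in one rectangle. We identify it with its projection to $I'$, and the induced roof $g_{J'}$ is piecewise $C^2$.

Inducing preserves the slope. Hence $f_J$ and $g_{J'}\circ\sigma$ are von Neumann roofs over $T_J\in\cD$, and their special flows are isomorphic. By Theorem~\ref{fixed} they are cohomologous. So we may take $B=J$.
\end{proof}

\section{Concluding remarks}

By Theorem~\ref{main}(1), the only automorphisms of $\cT$ are its own time maps, and any factor map between two of these flows is invertible. So the classification also holds up to weak isomorphism, and an isomorphism is unique up to a time shift. By Theorem~\ref{fixed}, $\cT$ is disjoint from $(T_{lt})_{t\in\R}$ for every $l>0$ with $l\ne1$.

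For a roof with one discontinuity over a typical rotation, the slope and the mean are the only parameters \cite{DK}. This is the value $\gen+\kappa=2$ of the count in Theorem~\ref{fixed}. In higher genus the slope is no longer enough. For example, over almost every exchange of four intervals with permutation $(4\,3\,2\,1)$, there is a one-parameter family of pairwise disjoint flows with the same slope and mean.

The theorems concern bases in $\cD$ and roofs that jump only at the discontinuities of the base. For $\kappa\ge2$ and different bases, Proposition~\ref{homology} identifies the absolute periods of the foliations but not the relative ones. We do not claim that $B$ can be taken to be an interval in that case.

\end{document}
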